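\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\DD}{\widehat{\mathcal{D}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}

\begin{document}

\title[Bergman projection induced by an arbitrary radial measure]
{One-weight inequality for the Bergman projection induced by an arbitrary radial measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\om$ be any radial measure on the unit disc, $v$ any weight and $1<p<\infty$. The Bergman projection $P_\om$ is shown to be bounded on $L^p_\om(v)$ if and only if its reproducing kernels satisfy
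$$
\|B_z\|_{L^p_\om(v)}\|B_z\|_{L^{p'}_\om(v^{1-p'})}\le C B_z(z).
$$
No doubling property of $\om$ and no representation of the kernel is assumed. The bounded maximal projections are also described. As consequences, the Bekoll\'e-Bonami theorem holds for all upper doubling measures, and Dostani\'c's moment condition characterizes the inequality for all radial $v$.
\end{abstract}

\maketitle

\section{Introduction and main results}

By a radial measure we mean a finite positive Borel measure $\om$ on $[0,1)$ with $\widehat\om(r)=\om([r,1))>0$ for all $r<1$. The same letter denotes the measure $r\,d\om(r)\,d\theta$ on the unit disc $\D$. Put
$$
L(x)=\int_\D|z|^{2x}\,d\om(z),\qquad B(\z)=\sum_{n=0}^\infty\frac{\z^n}{L(n)}.
$$
The Bergman space $A^2_\om$ of analytic functions in $L^2_\om$ has the reproducing kernels $B_z(\z)=B(\overline z\z)$. The Bergman projection and its maximal version are
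$$
P_\om h(z)=\int_\D h\overline{B_z}\,d\om,\qquad P^+_\om h(z)=\int_\D h|B_z|\,d\om.
$$
An $\om$-weight is a positive function $v\in L^1_\om$. For $1<p<\infty$ we write $L^p_\om(v)=L^p(v\,d\om)$, $\sigma=v^{1-p'}$ and $(v\om)(E)=\int_Ev\,d\om$. The one-weight problem asks when
\begin{equation}\label{oneweight}
\|P_\om h\|_{L^p_\om(v)}\le C\|h\|_{L^p_\om(v)}.
\end{equation}
Such inequalities are initially understood for test functions, that is, for bounded $h$ with compact support in $\D$.

We write $\om\in\DD$ if $\widehat\om(r)\le C\widehat\om(\frac{1+r}2)$. If in addition $\widehat\om(r)\ge2\widehat\om(1-c(1-r))$ for some $c\in(0,1)$, then $\om\in\mathcal D$. For the standard weights $(1-|z|^2)^a$, Bekoll\'e and Bonami \cite{B,BB} proved that \eqref{oneweight} is equivalent to
$$
B_{p,\om}(v)=\sup_S\frac{(v\om)(S)\,(\sigma\om)(S)^{p-1}}{\om(S)^p}<\infty,
$$
where $S$ runs over the Carleson squares. Pel\'aez, R\"atty\"a and Wick asked whether this extends to $\DD$. They proved it in \cite[Theorem~2]{PRW} for those $\om\in\mathcal D$ whose kernels have a certain integral representation. Duan, Hong, Wang and Wang \cite{DHWW} recently removed the representation for weights in $\mathcal D$, by using a kernel estimate of Pennanen, R\"atty\"a, Wang and Wu \cite{PRWW}. Both proofs pass through $P^+_\om$, which is unbounded even on $L^p_\om$ for weights in $\DD\setminus\mathcal D$ \cite[Theorem~9]{PR}.

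Outside $\mathcal D$, the results on the disc known to us concern radial $v$. For $v=1$ and $p\ne2$, Li and Wang \cite{LW} completed the work of Pel\'aez and R\"atty\"a \cite{PR} by showing that a radial weight satisfies \eqref{oneweight} exactly when it belongs to $\DD$. Pel\'aez, de la Rosa and R\"atty\"a \cite{PRR} showed that, for radial $v$, the Dostani\'c condition
$$
D_{p,\om}(v)=\sup_{n\ge0}\frac{\|z^n\|_{L^p_\om(v)}\|z^n\|_{L^{p'}_\om(\sigma)}}{L(n)}<\infty
$$
is necessary, and that it is sufficient when $v\om\in\mathcal D$. Doubling is not necessary for \eqref{oneweight}, since many exponential weights satisfy it with $v=\om^{p/2-1}$ \cite{AP,CP}.

Our main result solves the problem without any hypothesis on $\om$ or $v$.

\begin{theorem}\label{th:main}
Let $1<p<\infty$, let $\om$ be a radial measure and $v$ an $\om$-weight. Then $P_\om:L^p_\om(v)\to L^p_\om(v)$ is bounded if and only if
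$$
\KK_{p,\om}(v)=\sup_{z\in\D}\frac{\|B_z\|_{L^p_\om(v)}\|B_z\|_{L^{p'}_\om(\sigma)}}{B_z(z)}<\infty.
$$
Moreover, $\KK_{p,\om}(v)\le C(\om)\|P_\om\|^2$, and $\|P_\om\|$ is bounded in terms of $p$, $\om$ and any upper bound for $\KK_{p,\om}(v)$.
\end{theorem}

For $p=2$ the condition says that the product of the Berezin transforms of $v$ and $1/v$ is bounded. Conditions of this kind are familiar for the classical Bergman and Fock kernels \cite{Is,SZ}. The maximal projection requires one more condition, which involves neither $p$ nor $v$.

\begin{theorem}\label{th:plus}
Let $1<p<\infty$, let $\om$ be a radial measure and $v$ an $\om$-weight. Then $P^+_\om:L^p_\om(v)\to L^p_\om(v)$ is bounded if and only if $\KK_{p,\om}(v)<\infty$ and
\begin{equation}\label{plus}
\int_0^{2\pi}|B(re^{i\theta})|\,d\theta\le C\max_{n\ge0}\frac{r^n}{L(n)},\quad 0<r<1.
\end{equation}
\end{theorem}

In two situations the kernel can be eliminated from Theorem~\ref{th:main}. The first answers the question from \cite{PRW} for $1<p<\infty$, and the second removes the doubling hypothesis from \cite{PRR}.

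\begin{corollary}\label{co:doubling}
Let $1<p<\infty$, $\om\in\DD$, and let $v$ be an $\om$-weight. The following are equivalent:
\begin{enumerate}
\item[\rm(i)] $P_\om$ is bounded on $L^p_\om(v)$;
\item[\rm(ii)] $P_\om$ is bounded from $L^p_\om(v)$ to $L^{p,\infty}_\om(v)$;
\item[\rm(iii)] $B_{p,\om}(v)<\infty$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{co:radial}
Let $1<p<\infty$, let $\om$ be a radial measure and $v$ a radial $\om$-weight. Then $P_\om$ is bounded on $L^p_\om(v)$ if and only if $D_{p,\om}(v)<\infty$.
\end{corollary}

We do not determine the sharp dependence of $\|P_\om\|$ on $\KK_{p,\om}(v)$, and we do not study weak type estimates outside $\DD$.

The proof of Theorem~\ref{th:main} rests on the logarithmic concavity of the coefficients of $B$. In Section~\ref{S2} this gives a local scale, a partition of $\D$ into annuli, and the necessity. In Section~\ref{S3} we show that the weighted norm of an analytic function is determined near the boundary circles of these annuli. In Section~\ref{S4} a commutator identity shows that if $N=\|P_\om\|$ is finite, then $N\le CN^\gamma\log(2N)$ with $\gamma<1$. An approximation of $v$ then completes the proof. Theorem~\ref{th:plus} and Corollary~\ref{co:doubling} are proved in Sections~\ref{S5} and~\ref{S6}.

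Several ingredients have antecedents. Block decompositions adapted to a general radial weight go back to Lusky \cite{Lu}, and our choice of circles is related to the approximation of convex functions in \cite{AD}. The distribution in Lemma~\ref{le:peak} is the discrete zero-bias transform of Goldstein and Xia \cite{GX}. Inserting a peak function in the Cauchy kernel is a standard device for weighted $\overline\partial$-problems. The use of commutators to localize an inverse is in the spirit of Sj\"ostrand's proof of Wiener's lemma \cite{Sj}.

We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. From now on
$$
P=P_\om,\quad X=L^p_\om(v),\quad X'=L^{p'}_\om(\sigma),\quad
\alpha(z)=\|B_z\|_X,\quad\beta(z)=\|B_z\|_{X'}.
$$
The spaces $X$ and $X'$ are dual under $\langle f,g\rangle=\int f\overline g\,d\om$.

\section{Estimates for the Bergman kernel}\label{S2}

For $t<0$ define
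$$
K(t)=B(e^{2t}),\quad M(t)=\max_{n\ge0}\frac{e^{2nt}}{L(n)},\quad
\ell(t)=\frac{M(t)}{K(t)},\quad\kappa_t(n)=\frac{e^{2nt}}{L(n)K(t)},
$$
and let $n(t)$ be an index at which the maximum is attained. The function $L$ is decreasing and log-convex. Hence $\kappa_t$, extended by zero to the negative integers, is a log-concave probability distribution with maximum $\ell(t)$. Log-convexity also gives $L(x+\frac12)/L(x)\ge L(\frac12)/L(0)$, and so
\begin{equation}\label{half}
e^{2xt}/L(x)\lesssim K(t)\kappa_t(\lfloor x\rfloor),\quad 2x\in\N\cup\{0\}.
\end{equation}

\begin{lemma}\label{le:scale}
There is an absolute constant $c_0\in(0,\frac18]$ such that, for $t<0$ and $\ell=\ell(t)$:
\begin{enumerate}
\item[\rm(i)] $\kappa_t(n)\le e\ell\exp(-\ell|n-n(t)|/4)$;
\item[\rm(ii)] $\ell(t)\le2|t|$, and $t\mapsto\ell(t)$ is Lipschitz with an absolute constant;
\item[\rm(iii)] $|B(e^{2t+\lambda})|\asymp K(t)|e^{n(t)\lambda}|$ for $\lambda\in\C$ with $|\lambda|\le c_0\ell$;
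\item[\rm(iv)] $\int_0^{2\pi}|B(e^{2t+i\theta})|^p\,d\theta\asymp K(t)^{p-1}M(t)$ for $1<p<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j=\lceil e/\ell\rceil\le4/\ell$. Since $\kappa_t$ is unimodal and has mass one, $\kappa_t(n(t)\pm j)<\ell/e$. Log-concavity gives (i) for $|n-n(t)|\ge j$, and for the other $n$ it is trivial.

Since $1/L$ increases, $K(t)\ge M(t)/(1-e^{2t})$, whence $\ell\le2|t|$. The function $\ell$ is locally Lipschitz, and almost everywhere $\ell'=2\ell\sum_n(n(t)-n)\kappa_t(n)$. This is bounded by (i), which proves (ii).

For $|\lambda|\le\ell/8$, (i) gives $\sum_n\kappa_t(n)|e^{(n-n(t))\lambda}-1|\lesssim|\lambda|/\ell$. This implies (iii) and the lower bound in (iv). By unimodality, $|1-e^{i\theta}||B(e^{2t+i\theta})|\le2M(t)$. Together with $|B(e^{2t+i\theta})|\le K(t)$ this yields the upper bound.
\end{proof}

Fix an absolute constant $0<\eta\le c_0/4$ so small that $\ell(t)/2\le\ell(s)\le2\ell(t)$ for all $s$ in
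$$
U(t)=[t-\eta\ell(t),\,t+\eta\ell(t)].
$$
The function $\varphi=\log M$ is convex, has the subgradient $2n(t)$ at $t$, and tends to infinity as $t\to0$. Its \emph{defect} on an interval is the largest vertical distance between its graph and its chord. Put $t_0=-1/8$, and choose $t_{k+1}>t_k$ so that the defect on $J_k=[t_k,t_{k+1}]$ equals $2$. Since $\varphi$ is uniformly continuous on compact sets, $t_k\to0$.

\begin{lemma}\label{le:blocks}
The intervals $J_k$ have the following properties.
\begin{enumerate}
\item[\rm(i)] The intervals $U(t_k)$ are disjoint. If $\tau\in J_k$, then $U(\tau)$ meets no $J_i$ with $|i-k|>1$.
\item[\rm(ii)] There are integers $0\le n_0\le n_1\le\cdots$ such that $M(t)\asymp e^{2n_kt}/L(n_k)$ on $J_k$, with equality at some point of $J_k$.
\item[\rm(iii)] $\ell(t)\gtrsim\min\{t-t_k,\,t_{k+1}-t\}$ on $J_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{le:scale}(i), $0\le\varphi(s)-\varphi(t)-2n(t)(s-t)\le1$ for $|s-t|\le\ell(t)/8$. This range of $s$ therefore contains no $J_i$, and (i) follows because $\eta<1/16$.

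Let $t^*$ be an interior point of $J_k$ at which the defect is attained, and let $2\xi$ be the slope of the chord. Then $2\xi$ is a subgradient at $t^*$. By log-concavity, $n_k=\lfloor\xi\rfloor$ is a maximizing index for $M(t^*)$. On $J_k$ we have $0\le\varphi(t)-\varphi(t^*)-2\xi(t-t^*)\le2$, which gives (ii). It follows that
\begin{equation}\label{edge}
\frac{e^{2nt}}{L(n)}\le M(s)e^{2n(t-s)}\lesssim M(t)e^{2(n-n_k)(t-s)},\quad s,t\in J_k.
\end{equation}
Take $s=t_{k+1}$ for $n\ge n_k$ and $s=t_k$ for $n<n_k$. Summing over $n$ gives (iii).
\end{proof}

Let $R_0=\{|z|<e^{t_1}\}$ and $R_k=\{e^{t_k}\le|z|<e^{t_{k+1}}\}$ for $k\ge1$.

\begin{lemma}\label{le:L1}
There is $l=l(\om)\in\N$ such that the sets $\widetilde R_k=\bigcup_{|i-k|\le l}R_i$ satisfy
\begin{equation}\label{mass}
\int_{\widetilde R_k}|z|^{2n_k}\,d\om\ge\frac{L(n_k)}2.
\end{equation}
Moreover, every analytic function $f$ in $\D$ satisfies
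\begin{equation}\label{L1}
|f(z)|\le C(\om)B_z(z)\sum_je^{-|j-k|}\int_{R_j}|f|\,d\om,\quad z\in R_k.
\end{equation}
\end{lemma}

\begin{proof}
For $2x\in\N\cup\{0\}$ consider the convex function $g_x(t)=\varphi(t)-2xt+\log L(x)$. By \eqref{half} and Lemma~\ref{le:scale}(i),
$$
g_x\ge-C,\qquad\sum_xe^{-g_x(t)/2}\lesssim1/\ell(t).
$$
Choose $j=j(x)$ such that the minimum of $g_x$ over $[t_0,0)$ is attained in $J_j$. On every other $J_i$ the function $g_x$ is monotone and has defect $2$, so it varies by at least $2$. Thus $g_x\ge2|k-j|-C$ on $J_k$.

If $t\ge t_{j+2}$, then $n(t)>x$, and hence
$$
\int_{|z|\ge e^t}|z|^{2x}\,d\om\le e^{2(x-n(t))t}L(n(t))=L(x)e^{-g_x(t)}.
$$
If $t_0\le t\le t_{j-1}$, then $n(t)<x$, and the same bound holds for the integral over $|z|\le e^t$. Consequently $\int_{\widetilde R_j}|z|^{2x}d\om\ge L(x)/2$ for a sufficiently large $l$. For $x=n_k$ we may take $j=k$, because $g_x$ is non-negative and vanishes somewhere in $J_k$. This proves \eqref{mass}.

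The Taylor coefficients of $f$ now satisfy $|\widehat f(2x)|L(x)\le2\int_{\widetilde R_{j(x)}}|f|\,d\om$. For $|z|=e^t$ with $t\in J_k$ we obtain
$$
|f(z)|\le2M(t)\sum_xe^{-g_x(t)}\int_{\widetilde R_{j(x)}}|f|\,d\om
\lesssim K(t)\sup_je^{-|j-k|}\int_{\widetilde R_j}|f|\,d\om.
$$
For $|z|<e^{t_0}$ use the maximum principle and $B_z(z)\ge1/L(0)$.
\end{proof}

\begin{proposition}\label{pr:nec}
If $P$ is bounded on $X$ with norm $N$, then $\KK_{p,\om}(v)\le C(\om)N^2$.
\end{proposition}

\begin{proof}
Let $h$ and $h'$ be test functions in the unit balls of $X$ and $X'$. By duality $\|Ph'\|_{X'}\le N$. Hence \eqref{L1} and H\"older's inequality give $|Ph(z)Ph'(z)|\le C(\om)N^2B_z(z)$. The supremum of the left-hand side over $h$ and $h'$ is $\beta(z)\alpha(z)$.
\end{proof}

\begin{proposition}\label{pr:radial}
If $v$ is radial, then $\KK_{p,\om}(v)<\infty$ if and only if $D_{p,\om}(v)<\infty$.
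\end{proposition}

\begin{proof}
Write $V_n=\|z^n\|_X$ and $W_n=\|z^n\|_{X'}$. For fixed $t<0$ and $|u|=e^s$ put $K_*(u)=K(\frac{s+t}2)$ and $M_*(u)=M(\frac{s+t}2)$. By Lemma~\ref{le:scale}(iv),
\begin{equation}\label{radnorm}
\alpha(e^t)\asymp\|K_*^{1/p'}M_*^{1/p}\|_X,\qquad\beta(e^t)\asymp\|K_*^{1/p}M_*^{1/p'}\|_{X'}.
\end{equation}

Assume $\KK_{p,\om}(v)<\infty$. Given $n$, choose $t$ with $\sum_{j\le n}\kappa_t(j)=\frac12$. If $n\le n(t)$, log-concavity gives $\kappa_t(n-i)/\kappa_t(n)\le\kappa_t(n(t)-i)/\ell(t)$ for $i\ge0$, and summation gives $\kappa_t(n)\ge\ell(t)/2$. The case $n>n(t)$ is symmetric. Therefore
$$
K_*(u)\ge\tfrac12K(t)e^{-nt}|u|^n,\qquad M_*(u)\ge\tfrac12M(t)e^{-nt}|u|^n.
$$
Now \eqref{radnorm} yields $1\gtrsim M(t)e^{-2nt}V_nW_n\ge V_nW_n/L(n)$.

Conversely, assume $D_{p,\om}(v)<\infty$, fix $t$ and let $n=n(t)$. Since $L(\frac{j+n}2)\le V_nW_j$, the estimate \eqref{half} gives
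\begin{equation}\label{terms}
\frac{e^{jt}V_j}{L(j)}\lesssim\frac{e^{jt}}{W_j}\lesssim V_ne^{-nt}K(t)\,\kappa_t\big(\lfloor\tfrac{j+n}2\rfloor\big).
\end{equation}
Summing over $j$ we get $\|K_*\|_X\lesssim V_ne^{-nt}K(t)$.

To treat $M_*$, put $x_k=e^{-n_kt}W_{n_k}$. By \eqref{mass}, $L(n_k)\le2V_{n_k}\|z^{n_k}1_{\widetilde R_k}\|_{X'}$, and so $W_{n_k}\lesssim\|z^{n_k}1_{\widetilde R_k}\|_{X'}$. The sets $\widetilde R_k$ have bounded overlap, and $y^{n_k}\le\max\{y^{n_i},y^{n_j}\}$ for $y>0$ and $i\le k\le j$. Hence
$$
\sum_{k=i}^jx_k^{p'}\lesssim x_i^{p'}+x_j^{p'}.
$$
Each interval $(\lambda,2\lambda]$ therefore contains $x_k$ for only boundedly many $k$. By Lemma~\ref{le:blocks}(ii) and \eqref{terms},
$$
\|M_*\|_X^p\lesssim W_0^{-p}+\sum_kx_k^{-p}\lesssim\sup_j\left(\frac{e^{jt}}{W_j}\right)^p\lesssim\big(V_ne^{-nt}M(t)\big)^p.
$$
The analogous bounds hold in $X'$. H\"older's inequality in \eqref{radnorm} now gives $\alpha(e^t)\beta(e^t)\lesssim V_nW_ne^{-2nt}M(t)K(t)\lesssim K(t)$. The point $z=0$ corresponds to $n=0$ in $D_{p,\om}(v)$.
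\end{proof}

\section{Decomposition of the weighted norm}\label{S3}

In this section and the next we assume $\KK_{p,\om}(v)<\infty$. Constants may depend on $p$, $\om$ and an upper bound for $\KK_{p,\om}(v)$, but not otherwise on $v$. The hypothesis is symmetric in $(p,v,\alpha)$ and $(p',\sigma,\beta)$, so each statement has a dual version. The case $z=0$ shows that $\sigma\in L^1_\om$.

Let $\HH$ be the space of functions analytic in a neighbourhood of $\overline\D$. It contains $Ph$ for every test function $h$. A bounded real sequence $\Lambda$ acts on $\HH$ by $\Lambda f(z)=\sum\Lambda(n)\widehat f(n)z^n$. These operators commute, and $\overline{\Lambda B_w(z)}=\Lambda B_z(w)$. We call a measure $\mu$ on $\D$ \emph{Carleson} if $\|f\|_{L^p(\mu)}\lesssim\|f\|_X$ on $\HH$. The measure $v\,d\om$ is an example.

The reproducing formula and the hypothesis give
\begin{equation}\label{ab}
|B_w(z)|\le\alpha(w)\beta(z),\qquad\alpha(z)\beta(z)\asymp B_z(z).
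\end{equation}
If $|w|=e^t$ and $|\lambda|\le c_0\ell(t)/2$, then
\begin{equation}\label{local}
\alpha(we^\lambda)\asymp\alpha(w)|e^{n(t)\lambda}|,\qquad\beta(we^\lambda)\asymp\beta(w)|e^{n(t)\lambda}|.
\end{equation}
Indeed, both lower bounds follow from \eqref{ab} and Lemma~\ref{le:scale}(iii). By the same two facts, the product of the left-hand sides is comparable to the product of the right-hand sides. This gives the upper bounds.

For $\tau\ge t_0$ write $\Delta_w(z)=1+|z-w|/\ell(\tau)$. If $r>1$ and $s\in U(\tau)$, then
\begin{equation}\label{int}
\int_0^{2\pi}\Delta_{e^{s+i\theta}}(z)^{-r}\frac{d\theta}{\ell(\tau)}\le C(r),\quad z\in\D.
\end{equation}
We next construct peak functions that gain the factor $\Delta_w$ over the normalized kernels.

\begin{lemma}\label{le:peak}
For each $\tau\ge t_0$ there is a probability distribution $q_\tau$ on $\N\cup\{0\}$, depending only on $\om$ and $\tau$, such that $\Phi_\tau(\z)=\sum q_\tau(n)\z^n$ is analytic for $|\z|<e^{-2\tau}$ and
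$$
\|\Delta_w\Phi_\tau(\cdot/w)\|_{L^p(\mu)}\lesssim1/\beta(w)
$$
whenever $\log|w|\in U(\tau)$ and $\mu$ is Carleson.
\end{lemma}

\begin{proof}
Write $\ell=\ell(\tau)\le\frac14$, and let $\xi$ and $V$ be the mean and the variance of $\kappa_\tau$. By Lemma~\ref{le:scale}(i), $|\xi-n(\tau)|\lesssim1/\ell$. The set $|n-\xi|<1/(8\ell)$ has mass at most $\frac14+\ell\le\frac12$, so $V\gtrsim\ell^{-2}$. Define
$$
\Pi(\z)=\sum_n\kappa_\tau(n)\z^n,\quad G(\z)=\ell\sum_n(n-\xi)\kappa_\tau(n)\z^n,\quad
\Phi_\tau(\z)=\frac{G(\z)}{\ell V(\z-1)}.
$$
Then $G(1)=0$, $\Phi_\tau(1)=1$ and $q_\tau(n)=V^{-1}\sum_{j>n}(j-\xi)\kappa_\tau(j)\ge0$. We claim that
\begin{equation}\label{major}
(1+|\z-1|/\ell)|\Phi_\tau(\z)|\lesssim|G(\z)|+|\Pi(\z)|.
\end{equation}
For $|\z-1|\ge c_0\ell/2$ this follows from $V\gtrsim\ell^{-2}$. Otherwise $\z=e^\lambda$ with $|\lambda|\le c_0\ell$, and
$$
|\z^{-n(\tau)}G(\z)|\le\ell\sum_n|n-\xi|\kappa_\tau(n)|e^{(n-n(\tau))\lambda}-1|\lesssim|\lambda|/\ell.
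$$
Thus $|\Phi_\tau(\z)|\lesssim|\z|^{n(\tau)}\asymp|\Pi(\z)|$, and the claim follows.

Let $w=e^{s+i\theta}$ with $s\in U(\tau)$, and let $|\lambda|\le\eta\ell$. Then $\Pi(e^\lambda z/w)=B_{w'}(z)/K(\tau)$, where $w'=e^{2\tau-s+\overline\lambda+i\theta}$. By \eqref{ab}, and by \eqref{local} at $e^{\tau+i\theta}$,
$$
\|\Pi(e^\lambda\cdot/w)\|_X\lesssim|e^{n(\tau)\lambda}|/\beta(w).
$$
Since $G(\z)=\ell\,\partial_\lambda\big(e^{-\xi\lambda}\Pi(e^\lambda\z)\big)|_{\lambda=0}$, Cauchy's formula on $|\lambda|=\eta\ell$ gives $\|G(\cdot/w)\|_X\lesssim1/\beta(w)$. Both $\Pi(\cdot/w)$ and $G(\cdot/w)$ belong to $\HH$, so \eqref{major} finishes the proof.
\end{proof}

For $\tau\ge t_0$ let $m_\tau$ be the measure $\frac{ds\,d\theta}{|U(\tau)|\ell(s)}$ on the thin annulus $\{e^{s+i\theta}:s\in U(\tau)\}$. Put
$$
\|f\|_s^p=\int_0^{2\pi}\left|\frac{f(e^{s+i\theta})}{\beta(e^{s+i\theta})}\right|^p\frac{d\theta}{\ell(s)},\qquad
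[f]_\tau=\|f/\beta\|_{L^p(m_\tau)}.
$$
Thus $[f]_\tau^p$ is the average of $\|f\|_s^p$ over $U(\tau)$. The dual quantities, formed with $p'$ and $\alpha$, are denoted by $\|f\|'_s$ and $[f]'_\tau$.

\begin{lemma}\label{le:emb}
Let $f\in\HH$. Then $\|f\|_s\lesssim\|f\|_X$ for $s\in U(\tau)$ and $\tau\ge t_0$. Moreover, $\sum_k[f]_{t_k}^p\lesssim\|f\|_X^p$.
\end{lemma}

\begin{proof}
Let $\tau\in J_k$ and $|w|=e^s$. Apply \eqref{L1} to $f\Phi_\tau(\cdot/w)$ at the point $w$. By Lemma~\ref{le:blocks}(i), H\"older's inequality and the dual version of Lemma~\ref{le:peak},
$$
|f(w)|\lesssim\beta(w)\sum_je^{-|j-k|}\|f1_{R_j}/\Delta_w\|_X.
$$
Jensen's inequality and \eqref{int} give $\|f\|_s^p\lesssim\sum_je^{-|j-k|}\|f1_{R_j}\|_X^p$. Both assertions follow.
\end{proof}

The sequence $F_\tau(n)=\sum_{j\ge n}q_\tau(j)$ decreases from $F_\tau(0)=1$ to $0$. As a multiplier it imitates restriction to the disc $|z|<e^\tau$.

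\begin{lemma}\label{le:cut}
Let $\tau\ge t_0$, $f\in\HH$, and let $\mu$ be Carleson. Then
\begin{enumerate}
\item[\rm(i)] $\displaystyle\Big\|\frac1z\Big(1+\frac{||z|-e^\tau|}{\ell(\tau)}\Big)\big(F_\tau f-f1_{\{|z|<e^\tau\}}\big)\Big\|_{L^p(\mu)}\lesssim[f]_\tau$;
\item[\rm(ii)] $\|f1_{\{|\log|z|-\tau|\le\eta\ell(\tau)/4\}}\|_{L^p(\mu)}\lesssim[f]_\tau$;
\item[\rm(iii)] $\|q_\tau f\|_{L^p(\mu)}\lesssim\ell(\tau)[f]_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=\ell(\tau)$. Choose $s_-$ in the first quarter of $U(\tau)$ and $s_+$ in the last, with $\|f\|_{s_\pm}\lesssim[f]_\tau$. For $w=e^{s_\pm+i\theta}$ set
$$
H_\pm(z)=\int_0^{2\pi}|f(w)\Phi_\tau(z/w)|\frac{d\theta}\ell,\qquad
C_\pm(z)=\int_0^{2\pi}f(w)\Phi_\tau(z/w)\frac z{z-w}\frac{d\theta}{2\pi}.
$$
H\"older's inequality and \eqref{int} give $H_\pm(z)^p\lesssim\int|f(w)\Delta_w(z)\Phi_\tau(z/w)|^p\,d\theta/\ell$. Hence $\|H_\pm\|_{L^p(\mu)}\lesssim[f]_\tau$ by Lemma~\ref{le:peak}. Since $|q_\tau f|\le\ell H_\pm$, this proves (iii).

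The $n$th Laurent coefficient of $\Phi_\tau(\z)\z/(\z-1)$, for $n\ge0$, is $F_\tau(n)$ in $|\z|>1$ and $F_\tau(n)-1$ in $|\z|<1$. Therefore
$$
F_\tau f=C_-\ \text{ for }\ |z|\ge e^{\tau-\eta\ell/4},\qquad
F_\tau f-f=C_+\ \text{ for }\ |z|\le e^{\tau+\eta\ell/4}.
$$
In each of these regions $|z-w|\gtrsim\ell+||z|-e^\tau|$ on the relevant circle, and (i) follows. On their intersection $f=C_--C_+$, which gives (ii).
\end{proof}

By Lemma~\ref{le:emb}, the measures defining $\|f\|_\tau^p$, $[f]_\tau^p$ and $\sum_k[f]_{t_k}^p$ are Carleson. Hence Lemma~\ref{le:cut} yields
\begin{equation}\label{Fbdd}
\|F_\tau f\|_X\lesssim\|f\|_X,\qquad[F_\tau f]_\tau\lesssim[f]_\tau,\qquad\|f\|_\tau\lesssim[f]_\tau,
\end{equation}
and
\begin{equation}\label{transfer}
\sum_{k>i}[F_{t_i}f]_{t_k}^p+\sum_{k<i}[(1-F_{t_i})f]_{t_k}^p\lesssim[f]_{t_i}^p.
\end{equation}

We also need two classical results. Recall that $W\in A_p$ if $W(I)\,(W^{1-p'}(I))^{p-1}\le C|I|^p$ for all intervals $I\subset\mathbb R$, where $W(I)=\int_IW$.

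\begin{lettertheorem}[\cite{HMW,Mu}]\label{th:A}
Let $W\in A_p$ be $2\pi$-periodic. Then the Hardy-Littlewood maximal operator is bounded on $L^p(\mathbb R,W)$ and the Riesz projection is bounded on $L^p(\T,W)$. The bounds depend only on $p$ and the $A_p$-constant.
\end{lettertheorem}

By Stechkin's summation by parts argument, every bounded sequence of bounded variation is then a Fourier multiplier of $L^p(\T,W)$.

For $0<d\le\frac18$, write $W\in A_p(d)$ if $W$ is $2\pi$-periodic and the $A_p$-condition holds, with a constant $\lesssim1$, for $|I|\le d$. Adjacent intervals of length $d/2$ then have comparable masses for both $W$ and $W^{1-p'}$. The condition therefore holds for $|I|\le jd$ with a constant $C^j$. By a \emph{$d$-partition} we mean a partition of $\mathbb R$ into consecutive intervals $I_i$ of a common length $\pi/(3m)\in[d,2d]$, $m\in\N$. Repeated reflection extends $W|_{3I_i}$ to a $2\pi$-periodic weight $W_i\in A_p$ with constant $\lesssim1$.

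\begin{lemma}\label{le:samp}
Let $[a,b]\subset J_k$. For $\tau\in\{a,b\}$, the weight $\beta(e^{\tau+i\theta})^{-p}$ belongs to $A_p(b-a)$. Further, for $f\in\HH$,
\begin{equation}\label{samp}
\|f1_{\{e^a\le|z|<e^b\}}\|_X\lesssim[f]_a+[f]_b
\end{equation}
and
\begin{equation}\label{norm}
\|f\|_X^p\asymp\sum_j[f]_{t_j}^p.
\end{equation}
\end{lemma}

\begin{proof}
Put $D=b-a$ and $n=n_k$. Let $\nu$ be the restriction of $|z|^{pn}v\,d\om$ to
$$
a+\eta\ell(a)/4\le\log|z|\le b-\eta\ell(b)/4,
$$
viewed as a periodic measure in the coordinates $z=e^{s+iy}$. We treat the endpoint $b$, the argument for $a$ being symmetric. Define
$$
W(y)=\frac{e^{pnb}}{\beta(e^{b+iy})^p\ell(b)},\qquad W_*(y)=\frac{e^{p'nb}}{\alpha(e^{b+iy})^{p'}\ell(b)}.
$$
By \eqref{ab} and Lemma~\ref{le:blocks}(ii), $W_*\asymp L(n)^{p'}W^{1-p'}$.

Let $\eta\ell(b)/4\le d\le D$ and $z=e^{b-d/2+i\theta}$. Lemmas~\ref{le:scale}(ii) and~\ref{le:blocks}(iii) give $\ell\asymp d$ on $[b-3d/4,b-d/4]$. Let $I$ be the interval with center $\theta$ and length $c_1d$, where $c_1$ is a small absolute constant, and put $Q=[b-d,b]\times I$. By Lemmas~\ref{le:scale}(iii) and~\ref{le:blocks}(ii),
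$$
|B_z(e^{s+iy})|\asymp\frac{|z|^ne^{ns}}{dL(n)},\quad(s,y)\in Q.
$$
Apply Lemma~\ref{le:emb} and its dual to $B_z$, and multiply the results. We obtain
$$
\big(\nu(Q)+W(I)\big)^{1/p}W_*(I)^{1/p'}\left(\frac{|z|^n}{dL(n)}\right)^2
\lesssim\alpha(z)\beta(z)\asymp\frac{|z|^{2n}}{dL(n)},
$$
that is,
$$
\big(\nu(Q)+W(I)\big)^{1/p}\big(W^{1-p'}(I)\big)^{1/p'}\lesssim|I|.
$$
By \eqref{local}, $W$ is comparable to a constant on each interval of length $\ell(b)$. Hence $W\in A_p(c_1D)$, and so $W\in A_p(D)$. H\"older's inequality also gives $\nu(Q)\lesssim W(I)$. Since $\nu$ vanishes within distance $\eta\ell(b)/4$ of the line $s=b$, a covering argument shows that
\begin{equation}\label{box}
\nu([b-|I|,b]\times I)\lesssim W(I)\quad\text{for every interval }I.
\end{equation}

Let $g(\lambda)=e^{-n\lambda}f(e^\lambda)$ and $\lambda_0=s+i\theta$ with $a<s<b$. Apply the Poisson inequality in the strip $a<\operatorname{Re}\lambda<b$ to the bounded analytic function $g(\lambda)e^{(\lambda-\lambda_0)^2/D^2}$. The harmonic measure on each side of the strip is dominated by that of a half-plane. Thus $|g(\lambda_0)|\lesssim u_a(\lambda_0)+u_b(\lambda_0)$, where
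$$
u_\tau(\lambda_0)=\int_{\mathbb R}|g(\tau+iy)|\frac{|\tau-s|\,e^{-(y-\theta)^2/D^2}}{|\tau-s|^2+(y-\theta)^2}\,dy.
$$
Take a $D$-partition $\{I_i\}$, let $\nu_i$ be the part of $\nu$ over $I_i$, and put $g_b(y)=|g(b+iy)|$. We estimate $u_b$ in $L^p(\nu_i)$.

The contribution of $y\in3I_i$ is dominated by the Poisson integral of $g_b1_{3I_i}$. The set where this exceeds $x$ lies in the boxes over the components of the set where the maximal function of $g_b1_{3I_i}$ exceeds $cx$. Moreover, \eqref{box} holds for $\nu_i$ and $W_i$. By Theorem~\ref{th:A}, this contribution has norm $\lesssim\|g_b1_{3I_i}\|_{L^p(W)}$. For $|j|\ge2$, the contribution of $y\in I_{i+j}$ has norm at most a constant times
$$
e^{-(|j|-1)^2}\frac{W(I_i)^{1/p}}D\int_{I_{i+j}}g_b\,dy
\lesssim e^{-(|j|-1)^2}C^{|j|}\|g_b1_{I_{i+j}}\|_{L^p(W)}.
$$
Sum over $j$, and then take the $p$-norm in $i$ over one period. The $L^p(\nu)$-norm of $u_b$ over a period is thus $\lesssim\|f\|_b\lesssim[f]_b$. Together with the estimate for $u_a$ and Lemma~\ref{le:cut}(ii), this proves \eqref{samp}.

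Finally, $1=\langle1,B_w\rangle\le\|1\|_{X'}\alpha(w)$. Hence $\beta(w)\lesssim\|1\|_{X'}\lesssim1/\|1\|_X$ when $\log|w|\in U(t_0)$. Cauchy's formula on the circle $|w|=e^{s_+}$ from the proof of Lemma~\ref{le:cut} gives $\|f1_{\{|z|<e^{t_0}\}}\|_X\lesssim[f]_{t_0}$. Now \eqref{norm} follows from \eqref{samp} and Lemma~\ref{le:emb}.
\end{proof}

\section{One-weight inequality for $P_\om$}\label{S4}

Let $N\in[1,\infty]$ be the norm of $P$ on $X$, which is also its norm on $X'$. Since $X\subset L^1_\om$, a bound for test functions extends to all of $X$. For $\tau\ge t_0$ put
$$
S_\tau\psi=\int\psi(w)\frac{B_w}{\alpha(w)}\,dm_\tau(w),\qquad
S'_\tau\psi=\int\psi(w)\frac{B_w}{\beta(w)}\,dm_\tau(w).
$$
For a bounded real sequence $\Lambda$, let $\NN(\tau,\tau';\Lambda)$ be the norm from $L^p(m_\tau)$ to $L^p(m_{\tau'})$ of the integral operator with kernel
\begin{equation}\label{kernel}
\frac{\Lambda B_w(z)}{\alpha(w)\beta(z)}.
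\end{equation}
By duality,
$$
\NN(\tau,\tau';\Lambda)=\sup_{\|\psi\|_{L^p(m_\tau)}\le1}[\Lambda S_\tau\psi]_{\tau'}
=\sup_{\|\psi\|_{L^{p'}(m_{\tau'})}\le1}[\Lambda S'_{\tau'}\psi]'_\tau.
$$
With $w=e^{s+iy}$ and $z=e^{t+i\theta}$, the kernel \eqref{kernel} also defines an operator $T^\Lambda_{s,t}$ from $L^p(\T,dy/\ell(s))$ to $L^p(\T,d\theta/\ell(t))$. Minkowski's inequality gives
\begin{equation}\label{circles}
\NN(\tau,\tau';\Lambda)\le\sup\big\{\|T^\Lambda_{s,t}\|:s\in U(\tau),\ t\in U(\tau')\big\}.
\end{equation}
For $s\in U(\tau)$ and $\psi\in L^p(\T,dy/\ell(s))$ we have
\begin{equation}\label{synth}
\|f_\psi\|_X\lesssim N\|\psi\|,\quad\text{where}\quad f_\psi=\int_0^{2\pi}\psi(y)\frac{B_w}{\alpha(w)}\frac{dy}{\ell(s)}.
\end{equation}
Indeed, $|\langle f_\psi,h\rangle|\le\|\psi\|\,\|Ph\|'_s\lesssim N\|\psi\|\,\|h\|_{X'}$ by the dual of Lemma~\ref{le:emb}.

In the next two proofs we abbreviate $[f]_{(k)}=[f]_{t_k}$, $F_k=F_{t_k}$ and $S_k=S_{t_k}$.

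\begin{lemma}\label{le:N1}
Let $N_1=\sup_{j,k}\NN(t_j,t_k;1)$. Then $N\lesssim N_1$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{decay}
\NN(t_j,t_k;1)\lesssim N_1(1+|j-k|)^{-2}.
\end{equation}
By symmetry we may assume $j<k$. Fix an integer $r\ge1+2\max\{p,p'\}$. We may also assume $n=\lfloor(k-j-1)/(2r)\rfloor\ge1$. Choose disjoint sets $Z_1<\dots<Z_{2r}$, each consisting of $n$ consecutive integers strictly between $j$ and $k$. Put
$$
E_\nu=\frac1n\sum_{i\in Z_\nu}F_i,\qquad[f]_Z^p=\sum_{i\in Z}[f]_{(i)}^p.
$$
By \eqref{Fbdd} and \eqref{transfer}, each $E_\nu$ is bounded in the norm $\sup_i[f]_{(i)}$. If $Z$ lies above $Z_\nu$, then \eqref{transfer} gives
$$
[E_\nu f]_Z\lesssim\frac1n\sum_{i\in Z_\nu}[f]_{(i)}\le n^{-1/p}[f]_{Z_\nu}.
$$
The same bound holds for $1-E_\nu$ if $Z$ lies below $Z_\nu$.

Expand $1=\prod_{\nu=1}^{2r}(E_\nu+(1-E_\nu))$ into $4^r$ products $\Lambda$. Suppose $\Lambda$ contains $r$ factors of the form $E_\nu$. Removing them in decreasing order of $\nu$, and finally using $[f]_{Z_\nu}\le n^{1/p}\sup_i[f]_{(i)}$, we get
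$$
[\Lambda f]_{(k)}\lesssim n^{-(r-1)/p}\sup_i[f]_{(i)}.
$$
With $f=S_j\psi$ this yields $\NN(t_j,t_k;\Lambda)\lesssim n^{-2}N_1$. Otherwise $\Lambda$ contains $r$ factors of the form $1-E_\nu$. Removing them in increasing order from $[\Lambda S'_k\psi]'_{(j)}$ gives the same bound. This proves \eqref{decay}.

Let $h$ be a test function. By the dual of \eqref{norm} and the Hahn-Banach theorem, there are $\psi_j\in L^p(m_{t_j})$ with $\sum\|\psi_j\|^p\lesssim\|h\|_X^p$ and
$$
\langle g,h\rangle=\sum_j\int\frac g\alpha\,\overline{\psi_j}\,dm_{t_j},\quad g\in\HH.
$$
The choice $g=B_z$ gives $Ph=\sum_jS_j\psi_j$ pointwise. Hence $[Ph]_{(k)}\le\sum_j\NN(t_j,t_k;1)\|\psi_j\|$. The lemma follows from \eqref{decay}, Young's inequality and \eqref{norm}.
\end{proof}

Let $\Theta(x)=10x^3-15x^4+6x^5$, so that $\Theta(0)=0$, $\Theta(1)=1$ and $\Theta'(x)=30x^2(1-x)^2$. Put $\Gamma_{a,b}=\Theta(F_b)-\Theta(F_a)$, and let $\|\Gamma_{a,b}P\|$ denote the norm on $X$.

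\begin{lemma}\label{le:reduce}
If $N<\infty$, then
\begin{equation}\label{red1}
N\lesssim1+\sup_k\|\Gamma_{t_k,t_{k+1}}P\|.
\end{equation}
Moreover, if $[a,b]\subset J_k$, then
\begin{equation}\label{red2}
\|\Gamma_{a,b}P\|\lesssim\max_{\tau,\tau'\in\{a,b\}}\NN(\tau,\tau';F_b-F_a).
\end{equation}
\end{lemma}

\begin{proof}
Denote the supremum in \eqref{red1} by $N_2$. Let $f=Ph$, where $h$ is a test function with $\|h\|_X=1$, and fix $k\ge0$ and $n\in\N$. By Lemma~\ref{le:emb} there is $j\in(k,k+n]$ with $[f]_{(j)}\lesssim n^{-1/p}N$. If $k\ge n$, choose $i\in[k-n,k)$ in the same way. If $k<n$, take $i=0$, and note that $[f]_{(0)}\lesssim1$ because $|f|\le\beta$. Write
$$
f=\Theta(F_i)f+\Gamma_{t_i,t_j}f+(1-\Theta(F_j))f.
$$
Since $x$ divides $\Theta(x)$ and $1-x$ divides $1-\Theta(x)$, the estimates \eqref{Fbdd} and \eqref{transfer} give
$$
[Ph]_{(k)}\lesssim[f]_{(i)}+nN_2+[f]_{(j)}\lesssim1+nN_2+n^{-1/p}N.
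$$
The adjoint of the map $h\mapsto Ph/\beta$ from $X$ to $L^p(m_{t_k})$ is $S'_k$. Hence the dual of Lemma~\ref{le:emb} shows that $N_1\lesssim1+nN_2+n^{-1/p}N$. By Lemma~\ref{le:N1}, a sufficiently large constant $n$ gives \eqref{red1}.

For \eqref{red2} put $\Lambda=F_b-F_a$ and $\Lambda_0=F_a(1-F_a)$. Lemma~\ref{le:cut}(i) and \eqref{samp} give $\|\Lambda f\|_X\lesssim[f]_a+[f]_b$. Two applications of Lemma~\ref{le:cut}(i) give
$$
\|\Lambda_0f\|_X\lesssim\|1_{\{|z|<e^a\}}(1-F_a)f\|_X+[(1-F_a)f]_a\lesssim[f]_a.
$$
By Taylor's formula,
$$
\Gamma_{a,b}=30\Lambda_0^2\Lambda+30(1-2F_a)\Lambda_0\Lambda^2+Q(F_a,F_b)\Lambda^3
$$
for a fixed real polynomial $Q$. Thus $\Gamma_{a,b}$ is a sum of three terms $Q_1\Lambda Q_2$, where $\|Q_if\|_X\lesssim[f]_a+[f]_b$ and the dual estimates also hold. As in the proof of Lemma~\ref{le:N1}, the Hahn-Banach theorem applied to $g\mapsto\langle Q_2g,h\rangle$ gives
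$$
Q_2Ph=S_a\psi_a+S_b\psi_b,\qquad\|\psi_a\|+\|\psi_b\|\lesssim\|h\|_X.
$$
Therefore $\|Q_1\Lambda Q_2Ph\|_X\lesssim\sum_{\tau,\tau'\in\{a,b\}}[\Lambda S_\tau\psi_\tau]_{\tau'}$, which proves \eqref{red2}.
\end{proof}

The next lemma produces a power of $N$ smaller than one. Put $p_*=\min\{p,p'\}$ and $\gamma=2/(p_*+1)<1$.

\begin{lemma}\label{le:core}
Assume $N<\infty$. Let $[a,b]\subset J_k$, $\Lambda=F_b-F_a$, $\rho=b-a+\ell(a)+\ell(b)$ and $\tau,\tau'\in\{a,b\}$.
\begin{enumerate}
\item[\rm(i)] If $\max\{\ell(\tau),\ell(\tau')\}\gtrsim\rho$, then $\NN(\tau,\tau';\Lambda)\lesssim N^\gamma$.
\item[\rm(ii)] If $\tau$ is an endpoint of $J_k$, then $\NN(\tau,\tau;\Lambda)\lesssim1+N^2\rho/|J_k|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{circles} it suffices to estimate $T=T^\Lambda_{s,t}$ for $s\in U(\tau)$ and $t\in U(\tau')$. Let $T_\chi$ be the operator obtained by multiplying the kernel of $T$ by $\chi(\theta-y)$, and write $T_j$ when $\chi(x)=e^{ijx}$.

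Let $w=e^{s+iy}$, $z=e^{t+i\theta}$ and $r=e^{s+t}$. We have $\Lambda(0)=0$ and, for $n\ge1$,
$$
\frac{\Lambda(n)}{L(n)}-\frac{\Lambda(n-1)}{rL(n-1)}
=\Lambda(n)\frac{rL(n-1)-L(n)}{rL(n)L(n-1)}+\frac{(q_a-q_b)(n-1)}{rL(n-1)}.
$$
Multiplying by $(\overline wz)^n$ and summing, we obtain the commutator identity
\begin{equation}\label{comm}
\begin{split}
(1-e^{i(\theta-y)})\Lambda B_w(z)
&=\frac zr\,P\Big(\frac{r-|u|^2}u\,\Lambda B_w(u)\Big)(z)\\
&\quad+e^{i(\theta-y)}(q_a-q_b)B_w(z),
\end{split}
\end{equation}
where $P$ acts in the variable $u$. For $f\in\HH$,
$$
\Lambda f=f1_{\{e^a\le|u|<e^b\}}+(F_bf-f1_{\{|u|<e^b\}})-(F_af-f1_{\{|u|<e^a\}}),
$$
and $|r-|u|^2|\lesssim\rho+||u|-e^c|$ for $c\in\{a,b\}$. Hence Lemmas~\ref{le:emb} and~\ref{le:cut} give
$$
\Big\|\frac{r-|u|^2}u\Lambda f\Big\|_X+\|(q_a-q_b)f\|_X\lesssim\rho\|f\|_X.
$$
Integrate \eqref{comm} against $\psi(y)\,dy/(\alpha(w)\ell(s))$. We use \eqref{synth} for $\psi$ and for $e^{-iy}\psi$, then the last display, the bound $N$ for $P$, and Lemma~\ref{le:emb}. The result is $\|T-T_1\|\lesssim N^2\rho$. Modulations are isometries, so $\|T-T_j\|\lesssim|j|N^2\rho$.

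Fix $\chi_0\in C_c^\infty(-1,1)$ with $|\chi_0|\le\chi_0(0)=1$. For $0<\delta\le\pi$ let $\chi(x)=\chi_0(x/\delta)$ on $[-\pi,\pi]$, and for $\delta>\pi$ let $\chi=1$. Then $\sum\widehat\chi(j)=1$, $\sum|\widehat\chi(j)|\lesssim1$ and $\sum|j\widehat\chi(j)|\lesssim1/\delta$. Therefore
\begin{equation}\label{tail}
\|T-T_\chi\|\lesssim N^2\rho/\delta.
\end{equation}

(i) For fixed $z$, the $L^{p'}(dy/\ell(s))$-norm of the kernel \eqref{kernel} is $\|\Lambda B_z\|'_s/\beta(z)$. This is bounded, by the duals of Lemma~\ref{le:emb} and \eqref{Fbdd}. Thus
$$
|T_\chi\psi(\theta)|^p\lesssim\int_{|y-\theta|\le\delta}|\psi(y)|^p\frac{dy}{\ell(s)},
$$
and so $\|T_\chi\|\lesssim(\delta/\ell(t))^{1/p}$. Dually, $\|T_\chi\|\lesssim(\delta/\ell(s))^{1/p'}$. For $\delta=\rho N^{p_*\gamma}$, one of these bounds is $\lesssim N^\gamma$, and the right-hand side of \eqref{tail} equals $N^\gamma$.

(ii) Take $\delta=|J_k|$ and put $W(\theta)=\beta(e^{\tau+i\theta})^{-p}$. By \eqref{ab} and \eqref{local}, $\|T_\chi\|$ is comparable to the norm on $L^p(\T,W)$ of convolution with $\chi H$, where
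$$
\widehat H(n)=\Lambda(n)\cdot\frac{\kappa_\tau(n)}{\ell(\tau)}e^{(n-n(\tau))(s+t-2\tau)}.
$$
The first factor is bounded by $1$ and has variation at most $2$. The second is log-concave, and it is bounded by $e$ in view of Lemma~\ref{le:scale}(i). Hence $\widehat H$ and $\widehat{\chi H}=\widehat\chi*\widehat H$ have uniformly bounded size and variation.

By Lemma~\ref{le:samp}, $W\in A_p(\delta)$. On an interval $I_i$ of a $\delta$-partition, the convolution $(\chi H)*\psi$ depends only on $\psi|_{3I_i}$. Applying Theorem~\ref{th:A} with $W_i$ and summing over $i$ gives $\|T_\chi\|\lesssim1$. Now (ii) follows from \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The necessity is Proposition~\ref{pr:nec}. Assume $\KK=\KK_{p,\om}(v)<\infty$.

\emph{Step 1: if $N<\infty$, then $N\lesssim1$.} Let $i_0$ be the least positive integer with $2^{i_0}\ge N^2$. Divide $J_k$ at the points
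$$
t_k+2^{-i}|J_k|,\qquad t_{k+1}-2^{-i}|J_k|,\qquad1\le i\le i_0.
$$
Let $[a,b]$ be one of the resulting $2i_0$ intervals. By Lemma~\ref{le:blocks}(iii), each of its endpoints $c$ interior to $J_k$ satisfies $\ell(c)\gtrsim b-a$. Since $\ell$ is Lipschitz, $\rho\lesssim b-a+\ell(c)$ for either endpoint $c$. Hence Lemma~\ref{le:core}(i) applies unless $\tau=\tau'$ is an endpoint of $J_k$ and $\ell(\tau)<b-a$. In that case $\rho\lesssim b-a\le|J_k|/N^2$, and Lemma~\ref{le:core}(ii) gives a bound $\lesssim1$.

By \eqref{red2}, $\|\Gamma_{a,b}P\|\lesssim N^\gamma$ for each interval of the division. These operators add up to $\Gamma_{t_k,t_{k+1}}P$, so \eqref{red1} gives
$$
N\lesssim1+N^\gamma\log(2N).
$$
Since $\gamma<1$, we conclude that $N\lesssim1$.

\emph{Step 2: if $v$ is radial, then $N<\infty$.} Now $\alpha$ and $\beta$ are constant on circles. The sequence $e^{j(s+t)}/L(j)$ is unimodal, with maximum at $n=n(\frac{s+t}2)$. By Theorem~\ref{th:A} with $W=1$, and by Lemma~\ref{le:emb} and its dual,
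$$
\|T^1_{s,t}\|\lesssim\frac1{L(n)}\,\frac{e^{nt}}{\beta(e^t)\ell(t)^{1/p}}\,\frac{e^{ns}}{\alpha(e^s)\ell(s)^{1/p'}}
\asymp\frac{\|z^n\|_t\|z^n\|'_s}{L(n)}\lesssim D_{p,\om}(v).
$$
The last quantity is finite by Proposition~\ref{pr:radial}. Thus $N<\infty$ by \eqref{circles} and Lemma~\ref{le:N1}.

\emph{Step 3: the general case.} Since $v,\sigma\in L^1_\om$, the geometric mean
$$
v_0(z)=\exp\int_0^{2\pi}\log v(ze^{i\theta})\frac{d\theta}{2\pi}
$$
is a radial $\om$-weight. Its dual weight $\sigma_0$ is the geometric mean of $\sigma$. The integral form of H\"older's inequality and the rotation invariance of $\om$ give
$$
\|B_z\|_{L^p_\om(v_0)}\|B_z\|_{L^{p'}_\om(\sigma_0)}
\le\exp\int_0^{2\pi}\log(\alpha\beta)(ze^{i\theta})\frac{d\theta}{2\pi}\le\KK B_z(z).
$$
By Step 2, $P$ is bounded on $L^p_\om(v_0)$. It is therefore bounded on $L^p_\om(v_j)$, where
$$
v_j=\max\{\min\{v,jv_0\},\,v_0/j\},\quad j\in\N.
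$$
The quantity $\KK_{p,\om}$ is unchanged when the weight is multiplied by a constant. For the minimum of two weights we have, in obvious notation, $\alpha\le\min\{\alpha_1,\alpha_2\}$ and $\beta\le\beta_1+\beta_2$, so that $\alpha\beta\le\alpha_1\beta_1+\alpha_2\beta_2$. The maximum is treated symmetrically. Hence $\KK_{p,\om}(v_j)\le3\KK$.

By Step 1, the norms of $P$ on $L^p_\om(v_j)$ are bounded in terms of $p$, $\om$ and $\KK$. Finally, $v_j\to v$ and $v_j\le v+v_0$. Dominated convergence gives \eqref{oneweight} for test functions, with the same bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:radial}]
Combine Theorem~\ref{th:main} with Proposition~\ref{pr:radial}.
\end{proof}

\section{One-weight inequality for the maximal projection $P^+_\om$}\label{S5}

Give $\C^d$ the norm $\sum|x_i|$, and let $N(d)$ be the norm of $P$ on the $\C^d$-valued version of $X$. Clearly $N(d)\le\|P^+_\om\|$. Conversely, let $h\ge0$ be a test function, and partition its support into finitely many sets $E_i$. As their diameters tend to zero, $\sum_i|P(h1_{E_i})|\to P^+_\om h$ pointwise. Thus Fatou's lemma gives
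\begin{equation}\label{vector}
\|P^+_\om\|=\sup_dN(d).
\end{equation}

Suppose $\KK_{p,\om}(v)<\infty$. The estimates for a general function $f$ in \eqref{L1} and in Section~\ref{S3} come from pointwise domination by positive operators acting on $|f|$. They therefore hold for functions with values in any finite-dimensional normed space, with the same constants. The proofs of \eqref{synth} and of Lemmas~\ref{le:N1}, \ref{le:reduce} and~\ref{le:core}(i) use in addition only algebraic identities, H\"older's inequality and duality. Hence these statements hold for $\C^d$-valued functions, with $N(d)$ in place of $N$ and with constants independent of $d$. The Riesz projection was used only in Lemma~\ref{le:core}(ii) and in Step~2, and we need neither in vector-valued form.

\begin{lemma}\label{le:short}
If \eqref{plus} holds, then $|J_k|\lesssim\min\{\ell(t_k),\ell(t_{k+1})\}$.
\end{lemma}

\begin{proof}
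Let $b=t_{k+1}$, $D=|J_k|$, $\ell=\ell(b)$ and $x_j=\kappa_b(n_k+j)/\ell$. By Lemma~\ref{le:blocks}(ii) and \eqref{edge}, we have $x_0\gtrsim1$ and $x_{-j}\lesssim e^{-2jD}$ for $j>0$. Lemma~\ref{le:scale}(i) gives
$$
\sum_{x_j<\varepsilon}\ell x_j\le\sqrt\varepsilon\,\ell\sum_j\sqrt{x_j}\lesssim\sqrt\varepsilon.
$$
For a small absolute $\varepsilon$, the set $\{j:x_j\ge\varepsilon\}$ is therefore an interval of integers that contains $0$ and has at least $1/(2\ell)$ elements. At most $C/D$ of them are negative. So, if $D/\ell$ is large, it contains all $j$ with $0\le j\le1/(4\ell)$.

The sums $\sum_{1/D\le|j|\le m}e^{ij\theta}/j$ are uniformly bounded. Integrating them against $e^{-in_k\theta}B(e^{2b+i\theta})/M(b)$ and using \eqref{plus}, we get
$$
1\gtrsim\sum_{j\ge1/D}\frac{x_j-x_{-j}}j\ge\varepsilon\log\frac D\ell-C.
$$
Thus $D\lesssim\ell$. At $t_k$ the argument is the same with $j$ replaced by $-j$.
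\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:plus}]
Assume $\KK_{p,\om}(v)<\infty$ and \eqref{plus}. By Theorem~\ref{th:main}, $N(d)\le dN<\infty$. By Lemma~\ref{le:short}, Lemma~\ref{le:core}(i) applies to $[a,b]=J_k$ for all choices of $\tau$ and $\tau'$. Lemma~\ref{le:reduce} then gives $N(d)\lesssim1+N(d)^\gamma$ uniformly in $d$. Hence $P^+_\om$ is bounded by \eqref{vector}.

Conversely, assume that $P^+_\om$ is bounded. Then $\KK_{p,\om}(v)<\infty$ by Proposition~\ref{pr:nec}. For $t\ge t_0$, \eqref{synth} and Lemma~\ref{le:emb} show that $T^1_{t,t}$ is bounded on $\C^d$-valued functions, uniformly in $d$ and $t$. The argument for \eqref{vector} lets us replace its kernel by the modulus. Testing the resulting bilinear form on constant functions gives, with $w=e^{t+iy}$ and $z=e^{t+i\theta}$,
$$
\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{|B_w(z)|}{\alpha(w)\beta(z)}\,dy\,d\theta\lesssim\ell(t).
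$$
The numerator is symmetric in $w$ and $z$. By \eqref{ab} and the arithmetic-geometric mean inequality,
$$
\frac1{\alpha(w)\beta(z)}+\frac1{\alpha(z)\beta(w)}\gtrsim\frac1{K(t)}.
$$
Therefore $\int_0^{2\pi}|B(e^{2t+i\theta})|\,d\theta\lesssim\ell(t)K(t)=M(t)$. For $t<t_0$ this follows from $K(t)\le K(t_0)$ and $M(t)\ge1/L(0)$.
\end{proof}

\section{The Bekoll\'e-Bonami condition for upper doubling measures}\label{S6}

Let $\om\in\DD$. A dyadic decomposition of $[0,1)$ gives the well-known relations $L(x)\asymp\widehat\om(1-1/x)\asymp L(2x)$ for $x\ge1$; see \cite[Lemma~2.1]{Pe}. Thus $\Omega(d)=dL(1/d)$ is increasing and doubling, and $\om(S)\asymp\Omega(d)$ for a Carleson square $S$ of side $d$. Keeping only the terms with $n\asymp1/(1-r)$ shows that
\begin{equation}\label{low}
B(r)\gtrsim1/\Omega(1-r),\quad0\le r<1.
\end{equation}

\begin{lettertheorem}[{\cite[Theorem~1]{PRWW}}]\label{th:B}
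Let $W$ be a radial weight whose moments $W_x=\int_0^1r^xW(r)\,dr$ satisfy $W_x\lesssim W_{2x}$ for $x\ge1$. Then
$$
\Big|\sum_{n=0}^\infty\frac{\z^n}{2W_{2n+1}}\Big|\lesssim\frac x{W_x},\qquad x=\frac2{|1-\z|},\quad\z\in\D.
$$
\end{lettertheorem}

For $W(r)=\om(\{z:|z|>r\})$ we have $W_x=L(\frac{x+1}2)/(x+1)$, and the series equals $B'(\z)$. Integrating along the radius and using $|1-r\z|\asymp1-r+|1-\z|$, we obtain
\begin{equation}\label{up}
|B(\z)|+|1-\z||B'(\z)|\lesssim1/\Omega(|1-\z|),\quad\z\in\D.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{co:doubling}]
Assume (iii) and fix $z\in\D$. Choose $J\ge0$ with $2^{-J}\asymp1-|z|$. Let $S^0\subset\dots\subset S^J=\D$ be the Carleson squares centered on a radius through $z$, where $S^j$ has normalized side $2^{j-J}$. Rotation invariance gives $\om(S^j\setminus S^{j-1})\ge\om(S^j)/2$. By H\"older's inequality and (iii), $(\sigma\om)(S^j\setminus S^{j-1})\gtrsim(\sigma\om)(S^j)$. Hence the numbers $(\sigma\om)(S^j)$ grow geometrically, and \eqref{up} yields
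$$
\alpha(z)^p\lesssim\sum_j\frac{(v\om)(S^j)}{\om(S^j)^p}
\lesssim\sum_j(\sigma\om)(S^j)^{1-p}\lesssim(\sigma\om)(S^0)^{1-p}.
$$
Likewise $\beta(z)\lesssim(v\om)(S^0)^{-1/p}$. By H\"older's inequality and \eqref{low}, $\alpha(z)\beta(z)\lesssim1/\om(S^0)\lesssim B_z(z)$. Theorem~\ref{th:main} gives (i), and (i) clearly implies (ii).

Assume (ii). We use the classical argument with two squares, as in \cite{PRW}, but obtain the lower bound for the kernel differently. For small $d$ consider $G(\lambda)=\Omega(d)B(e^{-d\lambda})$ in the region $\operatorname{Re}\lambda>0$, $\frac12<|\lambda|<3$. By \eqref{up} and \eqref{low}, $|G|+|G'|\lesssim1$ and $G(1)\gtrsim1$. The two-constants theorem gives $y\in[1,2]$ with $|G(iy)|\gtrsim1$. Moreover, $|G-G(iy)|\le|G(iy)|/2$ within a distance of $iy$ that does not depend on $d$.

Consequently there is $\varepsilon=\varepsilon(\om)>0$ with the following property. If $S$ has side $\varepsilon d$, $S'=e^{-idy}S$, and $h\ge0$ is supported on $S$, then
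$$
|Ph|\gtrsim\frac1{\om(S)}\int_Sh\,d\om\quad\text{on }S'.
$$
The same holds with $S$ and $S'$ interchanged. Apply (ii) to test functions increasing to $\sigma1_S$, and then to test functions increasing to $\sigma1_{S'}$. This gives
$$
(\sigma\om)(S)^{p-1}(v\om)(S')\lesssim\om(S)^p,\qquad(\sigma\om)(S')^{p-1}(v\om)(S)\lesssim\om(S')^p.
$$
Multiplying these inequalities and using H\"older's inequality on $S'$ proves the bound in (iii) for all small squares.

For the remaining squares it suffices to show that $\sigma$ is $\om$-integrable on each disc $|z|\le r<1$. If $h\ge0$ is a test function supported there, then $Ph(0)=\|h\|_{L^1_\om}/L(0)$ and $|(Ph)'|\le C(r)\|h\|_{L^1_\om}$ on $\overline\D$. By the maximum principle, $|Ph|\gtrsim\|h\|_{L^1_\om}$ on some Carleson square of a fixed size. The $v\om$-measures of such squares are bounded below. Hence (ii) gives $\|h\|_{L^1_\om}\le C(r,v)\|h\|_X$, which is the required integrability.
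\end{proof}

\end{document}
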